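\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[letterpaper,total={5.8in,8.4in}]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ex}{\mathop{\mathbf{E}}\nolimits}
\newcommand{\D}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\DeclareMathOperator{\VN}{VN}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\sgn}{sgn}

\title{\large\bf The Fourier algebra determines a finitely generated group\\
up to virtual embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Fourier algebra $A(G)$, together with its norm, determines the group $G$. We study what it determines as an abstract algebra. For $G$ finitely generated and $H$ discrete, we show that $A(G)$ is a direct summand of a finite power of $A(H)$ if and only if a finite-index subgroup of $G$ embeds in $H$. It follows, for instance, that a group with the same Fourier algebra as $\SL_n(\ZZ)$, $n\ge3$, is commensurable with $\SL_n(\ZZ)$.

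We assume neither amenability, nor complete boundedness, nor any bound on norms. The proof adapts the method by which Goh and Hatami find blocks in boolean matrices of bounded factorization norm.
\end{abstract}

\section{Introduction}

The \emph{Fourier algebra} of a discrete group $G$ is the set $A(G)$ of convolutions $\xi*\eta$ with $\xi,\eta\in\ell^2(G)$, multiplied pointwise and normed by
\begin{equation}
\|u\|_{A}=\min_{u=\xi*\eta}\|\xi\|_2\|\eta\|_2 .
\end{equation}
It is a semisimple commutative Banach algebra whose characters are the evaluations at points of $G$~\cite{eym}. For abelian $G$ it is the convolution algebra $L^1(\widehat G)$, and for finite $G$ the norm of $u$ is the $\gamma_2$ factorization norm of the matrix $(u(ab))_{a,b\in G}$. The groups $G$ and $H$ are discrete throughout this paper.

As long as the norm is retained, the algebra loses no information.

\begin{theorem}[\cite{wal}]\label{thmwalter}
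If $A(G)$ and $A(H)$ are isometrically isomorphic algebras, then $G\cong H$.
\end{theorem}

Our subject is the isomorphism problem that remains when the norm is forgotten.

\begin{problem}\label{prob}
Suppose that $A(G)$ and $A(H)$ are isomorphic as algebras. How are $G$ and $H$ related?
\end{problem}

The question goes back to Helson~\cite{hel} in the setting of group algebras, and Cohen's homomorphism theorem~\cite{coh} answers it for abelian groups. For general groups, Y.~Kuznetsova and J.~Roydor~\cite{kr} ask whether the hypothesis on the norm in Theorem~\ref{thmwalter} is really needed to recover the group structure. Some loss is unavoidable. If $K$ is a subgroup of $G$, then multiplication by the indicator of a coset of $K$ is a contractive projection on $A(G)$, whose range is a copy of $A(K)$. Hence, as algebras,
\begin{equation}\label{eqsubgroup}
A(K)\hbox{ is a direct summand of }A(G),\qquad\hbox{and}\qquad A(G)\cong A(K)^n\hbox{ if }[G:K]=n<\infty .
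\end{equation}

Earlier work on Problem~\ref{prob} follows two lines. The first keeps the isomorphism close to an isometry. Pham~\cite{pha} showed that a contractive isomorphism suffices, and a little more room is allowed by the following result.

\begin{theorem}[\cite{kr}, Theorem 1.2]
There is an absolute constant $\epsilon_0>0$ such that if an algebra isomorphism $\Psi:A(G)\to A(H)$ has $\|\Psi\|\,\|\Psi^{-1}\|<1+\epsilon_0$, then $G\cong H$.
\end{theorem}

The second line allows any norm but restricts the groups. Call a map $G\to H$ \emph{piecewise affine} if its graph is a boolean combination of finitely many cosets in $G\times H$. Host~\cite{host} extended Cohen's theorem to virtually abelian groups. M.~Ilie and N.~Spronk reached all amenable groups, at the price of assuming that the isomorphism stays uniformly bounded on matrices over the algebra.

\begin{theorem}[\cite{is}, Theorem 3.7; see also~\cite{daws}]\label{thmis}
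If $H$ is amenable, then every completely bounded algebra isomorphism $A(H)\to A(G)$ is composition with a piecewise affine map $G\to H$.
\end{theorem}

Spronk's survey~\cite{spr} singles out the non-amenable case as an open question, even for completely bounded maps.

Our main theorem removes all of these hypotheses and shows that \eqref{eqsubgroup} is the only reason for one Fourier algebra to be a summand of a power of another. We say that $G$ \emph{virtually embeds} in $H$ if a finite-index subgroup of $G$ is isomorphic to a subgroup of $H$. We call $G$ \emph{exceptional} if it is not virtually abelian but has a finite-index subgroup whose commutator subgroup is finite. This class is very thin: it contains no group that is finitely generated, torsion-free, residually finite, or non-amenable.

\begin{theorem}[Main theorem]\label{thmmain}
Let $G$ be a finitely generated group, or any other group that is not exceptional, and let $H$ be any group. Then $A(G)$ is isomorphic, as an algebra, to a direct summand of $A(H)^n$ for some $n$ if and only if $G$ virtually embeds in $H$.
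\end{theorem}

This answers Problem~\ref{prob} up to finite index, in the following sense. Two groups are \emph{commensurable} if they have isomorphic subgroups of finite index.

\begin{corollary}\label{cormain}
Let $G$ and $H$ be groups, with $G$ not exceptional.
\begin{itemize}
\item[i)] If $A(G)\cong A(H)$, then each of $G$ and $H$ virtually embeds in the other.
\item[ii)] If $G$ and $H$ both have $\ZZ$ as a direct factor, then the converse of {\rm(i)} holds.
\item[iii)] Suppose that every embedding into $G$ of a finite-index subgroup of $G$ has image of finite index. If $A(G)\cong A(H)$, then $G$ and $H$ are commensurable.
\end{itemize}
\end{corollary}

\begin{proof}
In (i), Theorem~\ref{thmmain} shows that $G$ virtually embeds in $H$. If $H$ were exceptional, this would force $G$ to be virtually abelian. But a group is virtually abelian exactly when its Fourier algebra is amenable~\cite{fr}, so $H$ would be virtually abelian as well. Thus $H$ is not exceptional, and the theorem applies in the other direction too.

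In (ii), we have $A(G)\cong A(G)^n$ and $A(H)\cong A(H)^n$ for all $n$, by \eqref{eqsubgroup}. So $A(H)\cong A(G)\oplus R$ for some algebra $R$, whence
\[A(H)\cong A(G)\oplus A(G)\oplus R\cong A(G)\oplus A(H).\]
By symmetry the last algebra is also isomorphic to $A(G)$.

In (iii), take embeddings $\theta:G_1\to H$ and $\theta':H_1\to G$ of finite-index subgroups, and put $G_2=\theta^{-1}(H_1)$. Then $\theta'\theta(G_2)$ has finite index in $G$, so $\theta(G_2)$ has finite index in $H_1$.
\end{proof}

By (i), the algebra $A(G)$ of a finitely generated group knows whether $G$ is linear, residually finite, or virtually solvable. Part (iii) applies to polycyclic groups, to fundamental groups of closed aspherical manifolds, and, by superrigidity~\cite{mar}, to $\SL_n(\ZZ)$ for $n\ge3$. Part (ii) shows that commensurability cannot be expected in general: for free groups it gives $A(F_2\times\ZZ)\cong A(F_\infty\times\ZZ)$. We do not treat exceptional groups, and we do not decide whether the two indices in (iii) can be taken equal.

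The idea of the proof comes from the work of M.~K.~Goh and H.~Hatami~\cite{gh}. They show that a boolean matrix of bounded $\gamma_2$ norm, however sparse, has a constant fraction of its $1$-entries in disjoint all-$1$ blocks. Their tools are the logarithmic lower bound for threshold matrices, a trace inequality that forces rows to correlate, and a potential that adds up the squared lengths of the vectors in a factorization, weighted by the $1$-entries they account for. Now an isomorphism of Fourier algebras is composition with a bijection $\alpha:G\to H$. Consider the very sparse boolean matrix
\begin{equation}\label{eqmatrix}
\bigl((a,h),(b,k)\bigr)\longmapsto\one_{[\alpha(ab)=hk]},\qquad (a,h),(b,k)\in G\times H .
\end{equation}
It is a disjoint union of blocks when $\alpha$ is a homomorphism, and we shall see that one large block is enough to produce a virtual embedding. There are two obstacles to finding it. A non-amenable group offers no invariant way to count $1$-entries, and without complete boundedness the matrix need not have finite $\gamma_2$ norm.

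In Section~\ref{secmean} we use the threshold bound to construct, on every group, a mean that is invariant on all the functions we need. In Sections~\ref{secpattern} and~\ref{secfactor}, a trace computation shows that a positive fraction of the $1$-entries forms a boolean matrix with a bounded factorization, either for $\alpha$ or for its pointwise inverse. Section~\ref{secpotential} extracts a block by means of the potential, and Theorem~\ref{thmmain} is proved in Section~\ref{secproof}.

\section{The invariant mean}\label{secmean}

Let $\VN(G)$ be the von Neumann algebra generated by the left translations on $\ell^2(G)$. We identify each $g\in G$ with its translation, and each $x\in\VN(G)$ with its sequence of coefficients in $\ell^2(G)$. The trace is $\tau(x)=x(1)$, so that $\langle x,y\rangle=\tau(xy^*)$. We write $\|x\|_p=\tau(|x|^p)^{1/p}$, and $\|x\|_\infty$ for the operator norm. If $x$ is finitely supported, then $\|x\|_A=\|x\|_1$.

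An injection $\alpha:G\to H$ extends linearly to an isometry $T:\ell^2(G)\to\ell^2(H)$. For $M\ge1$, we call $\alpha$ \emph{$M$-admissible} if
\begin{equation}\label{eqadmissible}
\|Tx\|_p\le M\|x\|_p
\end{equation}
for $p\in\{1,\infty\}$ and all finitely supported $x$. By Kaplansky's density theorem and interpolation, \eqref{eqadmissible} then holds for all $x\in\VN(G)$ and $1\le p\le\infty$. Admissibility survives restriction to a subgroup, translation on either side in either group, and passage to the map $\alpha^-(g)=\alpha(g)^{-1}$.

Let $\D_M$ be the set of real functions on $G$ of the form $g\mapsto\langle Sg,g\rangle$, where $S$ is an operator on $\ell^2(G)$ with
\begin{equation}\label{eqS}
\|S\|\le M\qquad\hbox{and}\qquad|\langle Sx,y\rangle|\le M\|x\|_\infty\|y\|_1\quad\hbox{for all }x,y\in\VN(G).
\end{equation}
Put $\D=\bigcup_M\D_M$.

\begin{lemma}\label{lemD}
The set $\D_M$ is convex, compact under pointwise convergence, and invariant under inversion and under left and right translation. The indicator of any coset lies in $\D_1$. If $\alpha_1$ and $\alpha_2$ are $M$-admissible, then the indicator of $\{g:\alpha_1(g)=\alpha_2(g)\}$ lies in $\D_{M^2}$.
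\end{lemma}

\begin{proof}
The operators satisfying \eqref{eqS} form a convex set that is compact in the weak operator topology. This set is stable under conjugation by the unitaries induced by translations and inversion, since they preserve every $\|\cdot\|_p$. For a subgroup $K$, take $S$ to be the projection onto $\ell^2(K)$, which is a conditional expectation on $\VN(G)$. For the last claim take $S=T_2^*T_1$.
\end{proof}

A \emph{mean} is a positive unital functional $\nu$ on $\ell^\infty(G)$, and we write $\nu_bf(b)$ for $\nu(f)$. Means of bounded families of vectors or operators are taken in the weak or weak operator topology. By Lemma~\ref{lemD}, the pointwise mean of a family of functions in $\D_M$ is again in $\D_M$. This section is devoted to the following fact.

\begin{proposition}\label{propmean}
Every group $G$ has means $\mu$ and $\nu$ such that
\[\mu_af(ag)=\mu(f)\qquad\hbox{and}\qquad\nu_bf(gb)=\nu(f)\]
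for all $f\in\D$ and $g\in G$. In particular, both vanish on cosets of subgroups of infinite index.
\end{proposition}

We start with the threshold bound, in a form that uses the powers of a single unitary and therefore does not need complete boundedness. It says that the Toeplitz matrix $(\phi(i-j))_{i,j}$ below cannot resemble a large threshold matrix.

\begin{lemma}\label{lemthreshold}
Let $S$ satisfy \eqref{eqS}, let $V$ be a random unitary in $\VN(G)$, and put $\phi(k)=\ex\langle SV^k,V^k\rangle$. For every positive integer $D$,
\[\biggl|\sum_{k=1}^{D}\frac1k\Bigl(1-\frac kD\Bigr)\bigl(\phi(k)-\phi(-k)\bigr)\biggr|\le4M .\]
\end{lemma}

\begin{proof}
On the unit circle, $h_1(z)=\sum_{0<|k|\le D}z^k/k$ is bounded by $4$, and the Fej\'er kernel $h_2(z)=\sum_{|k|\le D}(1-|k|/D)z^k$ is nonnegative with average $1$. The sum in question is the average of $\ex\langle Sh_1(zV),h_2(zV)\rangle$ over $z$, and the average of $\|h_2(zV)\|_1=\tau(h_2(zV))$ is $1$.
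\end{proof}

Next we need a substitute for a free subgroup. A \emph{word} is a reduced word in the letters $z_1^{\pm1},z_2^{\pm1},\ldots$, and $w(g)$ is its value when $z_i$ is replaced by $g_i\in G$. A word is \emph{simple} if it is nonempty and no letter occurs twice; it may contain both $z_i$ and $z_i^{-1}$. Given $n$, the letters $z_i^{\pm1}$ have \emph{type} $+$ for $i\le n$ and type $-$ for $n<i\le2n$.

\begin{lemma}\label{lemletters}
Let $G$ be non-amenable, and let $\kappa_+,\kappa_-$ be finitely supported probability measures on $G$. There are numbers $\delta_n\to0$ and, for each $n\ge2$, random elements $g_1,\ldots,g_{2n}$ of $G$ with the following properties.
\begin{itemize}
\item[i)] If $w$ is simple, then $w(g)\ne1$ surely.
\item[ii)] If $w$ has no repeated index and begins with a letter of type $\pm$, then $w(g)=xy$, where $x$ has law $\kappa_\pm$ and is independent of $y$.
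\item[iii)] If $w$ has no repeated index and $w'\ne w$ is a rearrangement of its letters, then $|\ex\langle Sw(g),w'(g)\rangle|\le\delta_n\|S\|$ for every bounded operator $S$ on $\ell^2(G)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $N$ be the largest amenable normal subgroup of $G$. Then $G/N$ is infinite, and so is each of its nontrivial conjugacy classes, because the finite classes in any group form an amenable normal subgroup. Let $X$ be the union of the supports of $\kappa_\pm$.

We first choose $r_1,r_2,\ldots\in G$ such that $w(t)\notin N$ whenever $w$ is simple and $t_j\in Xr_jX^{-1}$ for all $j$. It is enough to consider cyclically reduced words up to rotation. If $j$ is the largest index in such a word, it has the form $z_j^{\pm1}u$ or $z_juz_j^{-1}v$, where $u,v$ involve smaller indices. In the second case $u$ is simple, so $u(t)\notin N$ by induction. In both cases, once the earlier $t_i$ and the two factors from $X$ are specified, the bad choices of $r_j$ lie in one coset of a subgroup of infinite index. There are finitely many such conditions, and by Neumann's lemma~\cite{neu} finitely many cosets of infinite index cannot cover $G$.

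Now build a random string for each $i\le2n$. Its length is uniform in $\{2,\ldots,n\}$. Its first and last positions are coloured by the type of $z_i$, and each other position is coloured $+$ or $-$ uniformly. A position of colour $c$ receives the element $xr^ex'^{-1}$, where $x,x'$ have law $\kappa_c$ and $e=\pm1$ is uniform. These choices are all made independently. The elements $r$ are assigned by a uniformly random injection from the positions of all the strings into $\{r_1,\ldots,r_{2n^2}\}$. Let $g_i$ be the product along the $i$th string. Reversing a string, while exchanging $x$ with $x'$ and $e$ with $-e$, inverts $g_i$ and preserves the joint law.

A simple word in the $g_i$ expands to a simple word in elements $t_j\in Xr_jX^{-1}$, which gives (i). In (ii) and (iii) we may assume by reversal that all exponents in $w$ are positive. Then (ii) holds with $x$ the first factor of the first string.

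For (iii), choose consecutive letters $z_iz_j$ of $w$ that do not appear consecutively, in that order, in $w'$. Condition on all the other strings and on the concatenation of strings $i$ and $j$, with all its colours and choices, but not on the place where it is cut in two. This determines $w(g)$. Call a cut \emph{possible} if both pieces have length in $\{2,\ldots,n\}$ and the colours on its two sides are the types of $z_i$ and $z_j$. All $K$ possible cuts are equally likely, since the probability of a configuration does not depend on the cut.

When $w'$ is expanded, neighbouring positions of the concatenation remain consecutive except at the cut. Different cuts thus give different arrangements of the same distinct letters. The quotient of two such arrangements reduces to a simple word, so the $K$ values of $w'(g)$ are distinct. Their average has $\ell^2$-norm $K^{-1/2}$, and therefore
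\[|\ex\langle Sw(g),w'(g)\rangle|\le\|S\|\ex K^{-1/2}.\]
If the concatenation has length $\ell$, then $\min(\ell-3,2n+1-\ell)$ cuts satisfy the condition on lengths, and all but four of the colours are independent and uniform. So $K\to\infty$ in probability as $n\to\infty$. Since $K\ge1$ and its law depends only on $n$ and the two types, (iii) follows.
\end{proof}

The proof of Proposition~\ref{propmean} combines a standard use of minimal convex flows~\cite{gla} with the free central limit theorem~\cite{vdn}. A failure of invariance will yield a bounded operator that reads off the type of the first letter of a word, like the free Hilbert transforms of Mei and Ricard~\cite{mr}, and Lemma~\ref{lemthreshold} forbids this.

\begin{proof}[Proof of Proposition~\ref{propmean}]
It suffices to find $\nu$, as $\mu$ can be its image under inversion, and we may assume that $G$ is non-amenable. The group acts on means by $(g\nu)(f)=\nu_bf(gb)$. Let $\mathcal N$ be a minimal nonempty invariant weak$^*$ compact convex set of means. Given $f\in\D_M$, let $c_+$ and $c_-$ be the maximum and minimum of $\nu(f)$ over $\nu\in\mathcal N$. We shall prove that $c_+=c_-$, so that any member of $\mathcal N$ will do.

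Fix $\nu_0\in\mathcal N$ and put $F(g)=(g\nu_0)(f)$. This is a mean of right translates of $f$, so $F(g)=\langle Sg,g\rangle$ for some $S$ satisfying \eqref{eqS}. By minimality, $\sup_x(x\nu)(f)=c_+$ and $\inf_x(x\nu)(f)=c_-$ for every $\nu\in\mathcal N$. Given $\epsilon>0$, the minimax theorem therefore supplies finitely supported probability measures $\kappa_\pm$ such that $\sum_x\kappa_\pm(x)(x\nu)(f)$ is within $\epsilon$ of $c_\pm$ for all $\nu\in\mathcal N$. Taking $\nu=y\nu_0$, we get
\begin{equation}\label{eqkappa}
\Bigl|\sum_x\kappa_\pm(x)F(xy)-c_\pm\Bigr|\le\epsilon\qquad\hbox{for all }y\in G .
\end{equation}
Take $g_1,\ldots,g_{2n}$ from Lemma~\ref{lemletters}, and independent uniform points $\zeta_i$ on the unit circle. Let $\psi$ be the random $*$-homomorphism from the group algebra of the free group on $z_1,\ldots,z_{2n}$ to $\VN(G)$ with $\psi(z_i)=\zeta_ig_i$.

Call an element $x$ of that group algebra, depending on $n$, \emph{flat} if it is supported on words of bounded length and $|x(w)|=O(n^{-|w|/2})$. We claim that for flat $x$ and $y$,
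\begin{equation}\label{eqflat}
\ex\langle\psi x,\psi y\rangle=\langle x,y\rangle+O(1/n).
\end{equation}
Expand the left side over pairs of words $w,w'$. The pairs with $w=w'$ give $\langle x,y\rangle$. Averaging over the $\zeta_i$ kills any other pair unless each index has total exponent zero in $w^{-1}w'$. If each index present occurs just twice in the pair, then $w^{-1}w'$ reduces to a simple word and the term vanishes by Lemma~\ref{lemletters}(i). The remaining pairs of given lengths number $O(n^{(|w|+|w'|)/2-1})$, which proves \eqref{eqflat}.

The part $x'$ of a flat $x$ carried by words with a repeated index has $\|x'\|_2^2=O(1/n)$, so $\ex\|\psi x'\|_2^2=O(1/n)$ by \eqref{eqflat}. For two words without repeated indices, the average of $\langle S\psi w,\psi w'\rangle$ over the $\zeta_i$ vanishes unless $w'$ is a rearrangement of $w$. Hence parts (ii) and (iii) of Lemma~\ref{lemletters}, with \eqref{eqkappa}, show the following. If $x$ is flat and every word in its support begins with a letter of type $\pm$, then
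\begin{equation}\label{eqfirstletter}
\bigl|\ex\langle S\psi x,\psi x\rangle-c_\pm\|x\|_2^2\bigr|\le\epsilon\|x\|_2^2+o(1)\qquad\hbox{as }n\to\infty .
\end{equation}

Let $s_\pm$ be $(2n)^{-1/2}$ times the sum of the $2n$ letters of type $\pm$. Multiplication by $s_\pm$ preserves flatness, since each coefficient of the product draws on at most one shorter word and at most $2n$ longer ones. The moments of $s_\pm$ count closed walks on the $2n$-regular tree, and converge to those of the semicircle law. By \eqref{eqflat}, so do the moments of $\psi s_\pm$ with respect to $\ex\tau$. With the convention $\sgn0=1$, define the unitary
\[V=\sgn(\psi s_+)\sgn(\psi s_-).\]

Fix $D$ and $\eta>0$, and choose an odd real polynomial $q$ at distance less than $\eta$ from $\sgn$ in $L^{4D}$ of the semicircle law. For large $n$, the distance from $q(\psi s_\pm)$ to $\sgn(\psi s_\pm)$ in $L^{4D}(\ex\tau)$ is then less than $\eta$. For $1\le k\le D$ put
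\[x_k=\bigl(q(s_+)q(s_-)\bigr)^k\qquad\hbox{and}\qquad x_{-k}=\bigl(q(s_-)q(s_+)\bigr)^k .\]
Replacing one factor at a time and using H\"older's inequality gives
\[\bigl(\ex\|V^{\pm k}-\psi x_{\pm k}\|_2^2\bigr)^{1/2}\le2D\eta(1+\eta)^{2D}.\]
As $q$ is odd, $q(s_\pm)$ is supported on nonempty words in letters of type $\pm$. So every word in the support of $x_{\pm k}$ begins with a letter of type $\pm$, and \eqref{eqfirstletter} applies. Choosing $\eta$ small and then $n$ large, we obtain
\[\bigl|\ex\langle SV^{\pm k},V^{\pm k}\rangle-c_\pm\bigr|\le2\epsilon\qquad\hbox{for }1\le k\le D .\]
Lemma~\ref{lemthreshold} now gives $(c_+-c_--4\epsilon)\sum_{k\le D}(1/k-1/D)\le4M$. The sum tends to infinity with $D$, and $\epsilon$ was arbitrary, so $c_+=c_-$.
\end{proof}

\section{The density of a pattern}\label{secpattern}

In this section and the next two, $\alpha:G\to H$ is $M$-admissible, and no finite-index subgroup of $G$ has finite commutator subgroup. By a theorem of Kaniuth~\cite{kan}, the latter condition implies that $\VN(G)$ is of type $\mathrm{II}_1$. Consequently, for every $d$ we may write
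\begin{equation}\label{eqpartition}
1=p_1+\cdots+p_d
\end{equation}
with mutually orthogonal, equivalent projections $p_l\in\VN(G)$, each of trace $1/d$.

Take $\mu$ and $\nu$ from Proposition~\ref{propmean}. For bounded functions of \emph{row variables} $a_i$ and \emph{column variables} $b_j$ in $G$, we now write
\[\ex=\mu_{a_1}\cdots\mu_{a_n}\nu_{b_1}\cdots\nu_{b_n},\]
the rightmost mean being taken first. This is a positive unital functional. We never assume that the means commute.

A \emph{pattern} of length $2k$, where $k\ge2$, is a sequence of pairs $(i_1,j_1),\ldots,(i_{2k},j_{2k})\in[n]^2$. Given $x_1,\ldots,x_{2k}\in\VN(G)$, put
\begin{equation}
W(x_1,\ldots,x_{2k})=\ex\tau(y_1y_2^*\cdots y_{2k-1}y_{2k}^*),\qquad\hbox{where }y_r=T(a_{i_r}x_rb_{j_r}).
\end{equation}
We abbreviate $W(x,\ldots,x)$ to $W(x)$ and call $W(1)$ the \emph{density} of the pattern. For any two positions $r\ne s$, H\"older's inequality gives
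\begin{equation}\label{eqholder}
|W(x_1,\ldots,x_{2k})|\le M^{2k-2}\|x_r\|_2\|x_s\|_2\prod_{t\ne r,s}\|x_t\|_\infty .
\end{equation}

A pattern is \emph{paired} if every row index that appears does so exactly twice, at one odd and one even position, and the same holds for column indices. Positions sharing a row or column index are \emph{partners}, and a paired pattern is \emph{connected} if the graph of partners is connected. It is a \emph{cycle} if all cyclically adjacent positions are partners. In a cycle, one neighbour of each position must be its row partner and the other its column partner. So there are two kinds of cycles: \emph{positive} ones, where $j_1=j_2$, and \emph{negative} ones, where $i_1=i_2$.

\begin{lemma}\label{lemsplit}
The density of a paired pattern is unchanged if $a_1$ is given any fixed value instead of being averaged. If the pattern is also connected, then $W(1)=\sum_{l=1}^dW(p_l)$.
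\end{lemma}

\begin{proof}
Suppose first that all the $x_r$ lie in $G$. As a function of any one variable that appears, $\tau(y_1y_2^*\cdots y_{2k}^*)$ is the indicator of the set where two translates of $\alpha$ agree. It belongs to $\D_{M^2}$ by Lemma~\ref{lemD}, and still does after the means to the right of that variable have been taken. By Proposition~\ref{propmean} we may therefore substitute $gb_j$ for $b_j$, or $a_ig$ for an averaged $a_i$. Substituting $gb_j$ for every $b_j$ and $a_ig^{-1}$ for every $a_i$ with $i\ge2$ has the effect of replacing $a_1$ by $a_1g$. This proves the first claim.

Let the odd position $r$ and the even position $s$ share a column index, and fix the other $x_t\in\VN(G)$. By \eqref{eqholder}, $W=\langle Bx_r,x_s\rangle$ for a bounded operator $B$ on $\ell^2(G)$. The substitution rule extends by linearity and \eqref{eqholder} to all arguments in $\VN(G)$, and says that $B$ commutes with right translations. So $B$ commutes with right multiplication by $\VN(G)$, and
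\[\langle Bp_l,p_{l'}\rangle=\langle(Bp_l)p_l,p_{l'}\rangle=\langle Bp_l,p_{l'}p_l\rangle=0\qquad\hbox{for }l\ne l'.\]
Row partners are treated in the same way, with left multiplication. Now expand every argument of $W(1)$ by \eqref{eqpartition}. A term vanishes unless partners receive the same projection, and in a connected pattern this leaves only the terms $W(p_l)$.
\end{proof}

The next lemma explains why only homomorphisms and anti-homomorphisms can appear. Its proof uses the preservation of row and column square functions, as in the noncommutative Khintchine inequalities (see~\cite{hp}).

\begin{lemma}\label{lemnoncycle}
If a paired pattern of length $2k$ is not a cycle, then $|W(p_l)|\le2M^{2k-1}d^{-3/2}$ for each $l$. If it is also connected, then its density is zero.
\end{lemma}

\begin{proof}
Write $p=p_l$. The map $Z(x)=\mu_a(axa^{-1})$ is a contraction on $\ell^2(G)$. For $g,g'\in G$, the set of $a$ with $aga^{-1}=g'$ is empty or a coset, so Proposition~\ref{propmean} gives $Z(gxg^{-1})=Z(x)$. Thus $Z(xy)=Z(yx)$ on $\VN(G)$, and $Z$ takes the same value at equivalent projections. It follows that $\mu_a(apa^{-1})=1/d$, and likewise $\nu_b(b^{-1}pb)=1/d$.

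Put $y_{ij}=T(a_ipb_j)$, $R=\ex(y_{11}y_{11}^*)$ and $R'=\ex(y_{11}^*y_{11})$. If $i\ne i'$ and $j\ne j'$, then
\begin{equation}\label{eqRR}
\ex\|y_{ij}^*y_{i'j'}\|_2^2=\ex\langle y_{ij}y_{ij}^*,y_{i'j'}y_{i'j'}^*\rangle=\|R\|_2^2,\qquad
\ex\|y_{ij}y_{i'j'}^*\|_2^2=\|R'\|_2^2,
\end{equation}
because each mean acts on just one side of the inner product. Let $x=m^{-1/2}\sum_{i\le m}\zeta_ia_ipb_i$, with the $\zeta_i$ independent and uniform on the unit circle. Average the inequality $\|Tx\|_4^4\le M^4\|x\|_4^4$ over the $\zeta_i$, apply $\ex$ with $m$ variables of each kind, and let $m\to\infty$. By \eqref{eqRR}, and the same identities without $T$, this yields
\[\|R\|_2^2+\|R'\|_2^2\le2M^4/d^2 .\]

In a paired pattern that is not a cycle, some two cyclically adjacent positions share neither index. By \eqref{eqRR}, the $\ell^2$-norm of the product of those two factors has mean at most $2M^2/d$. The product of the other $2k-2$ factors has $\ell^2$-norm at most $M^{2k-3}d^{-1/2}$. The Cauchy--Schwarz inequality gives the first claim. In the connected case, Lemma~\ref{lemsplit} then gives $|W(1)|\le2M^{2k-1}d^{-1/2}$ for every $d$.
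\end{proof}

\section{The factorization}\label{secfactor}

We now put a measure on the columns of the matrix \eqref{eqmatrix}. For a set $E\subseteq G\times H$ whose fibres $E_b=\{k:(b,k)\in E\}$ have bounded size, let $m(E)=\nu_b|E_b|$. By Stone's representation theorem, we may regard these sets as the compact open subsets of a locally compact space $\Omega$, and $m$ as a Radon measure on it. Subsets of $\Omega$ are considered up to null sets. The action $h\cdot(b,k)=(b,hk)$ of $H$ preserves $m$.

Row $(a,h)$ of the matrix is the indicator $\omega_{a,h}\in L^2(\Omega)$ of the set
\[\Gamma_{a,h}=\{(b,k):\alpha(ab)=hk\},\]
which has measure $1$. Two distinct rows with the same $a$ are disjoint, and since $\alpha$ is injective, so are two with the same $h$. Let $\HH$ be the closed span of the rows, and write $\omega=\omega_{1,1}$. Let $P_a$ be the orthogonal projection onto the closed span of $\{\omega_{a,h}:h\in H\}$, and define
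\begin{equation}
C=\mu_aP_a .
\end{equation}
Then $0\le C\le1$. Like each $P_a$, the operator $C$ has range in $\HH$, commutes with the action of $H$, and takes nonnegative functions to nonnegative functions.

For $x\in\ell^2(H)$, let $[x,a]=\sum_hx(h^{-1})\omega_{a,h}$; its fibre over $b$ is $x\alpha(ab)$. In terms of
\[\Phi(a,a')=\nu_b\bigl(\alpha(ab)\alpha(a'b)^{-1}\bigr)\in\VN(H),\]
we have
\begin{equation}\label{eqPhi}
\bigl\langle[x,a],[x',a']\bigr\rangle=\langle x\Phi(a,a'),x'\rangle\qquad\hbox{and}\qquad P_{a'}[x,a]=[x\Phi(a,a'),a'].
\end{equation}

\begin{lemma}\label{lemrep}
There is a unitary representation $\pi$ of $G\times H$ on $\HH$ with $\pi(\gamma)\omega_\beta=\omega_{\beta\gamma^{-1}}$, and it commutes with $C$. Every positive cycle of length $2k$ has density $\langle C^{k-1}\omega,\omega\rangle$.
\end{lemma}

\begin{proof}
Lemma~\ref{lemD} and Proposition~\ref{propmean} show that $\Phi(ag,a'g)=\Phi(a,a')$. So the inner products of rows are invariant under right translation, and $\pi$ exists. Conjugation by $\pi(g,h)$ takes $P_a$ to $P_{ag^{-1}}$. Moreover, by \eqref{eqPhi},
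\[\langle P_a\omega_{a',h'},\omega_{a'',h''}\rangle=\nu_b\nu_{b'}\,\tau\bigl(h'^{-1}\alpha(a'b)\alpha(ab)^{-1}\alpha(ab')\alpha(a''b')^{-1}h''\bigr),\]
which lies in $\D_{M^2}$ as a function of $a$. The invariance of $\mu$ now shows that $\pi$ commutes with $C$.

Consider a positive cycle whose row variables, in cyclic order, are $c_1,\ldots,c_k$. Since multiplication is separately weakly continuous, taking the column means in any order gives
\[\tau\bigl(\Phi(c_1,c_2)\cdots\Phi(c_k,c_1)\bigr)=\langle P_{c_k}\cdots P_{c_2}\omega_{c_1,1},\omega_{c_1,1}\rangle .\]
As $\tau$ is a trace, we may assume that $c_1$ is the variable averaged last. The other means turn each projection into $C$, and $\langle C^{k-1}\omega_{c_1,1},\omega_{c_1,1}\rangle$ does not depend on $c_1$.
\end{proof}

The same construction applies to $\alpha^-$, with $\Phi^-(a,a')=\nu_b(\alpha(ab)^{-1}\alpha(a'b))$. We transport it by the measure-preserving involution $(b,k)\mapsto(b,k^{-1})$, which carries row $(a,1)$ of $\alpha^-$ to $\omega_{a,1}$. Call the resulting operators $P_a^-$ and $C_-$, and write $C_+=C$. Up to rotation, negative cycles for $\alpha$ are positive cycles for $\alpha^-$, so their density is $\langle C_-^{k-1}\omega,\omega\rangle$.

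Let $Q_\pm$ be the projection onto the closure of the range of $C_\pm$, and let $\sigma_\pm$ be the spectral measure of $C_\pm$ at $Q_\pm\omega$. It is carried by $(0,1]$. We can now prove the trace inequality that takes the place of a bound on the $\gamma_2$ norm.

\begin{lemma}\label{lemtrace}
The measure $\sigma=\sigma_++\sigma_-$ has total mass $1$, and $\int t^{-1/2}\,d\sigma(t)\le M$.
\end{lemma}

\begin{proof}
Take $d=n$ in \eqref{eqpartition}. Let $\zeta_i,\zeta_j'$ be independent and uniform on the unit circle, and include their average in $\ex$ as the first to be taken. Put
\[\xi=n^{-1/2}\sum_{i\le n}\zeta_ia_i,\qquad\eta=n^{-1/2}\sum_{j\le n}\zeta_j'b_j,\qquad Y_l=T(\xi p_l\eta).\]
Define a compactly supported measure $\rho_n$ on $[0,\infty)$ by
\[\int f\,d\rho_n=\sum_{l=1}^n\ex\tau\bigl(Y_lY_l^*f(Y_lY_l^*)\bigr)\]
for continuous $f$. Since $\ex\|Y_l\|_2^2=1/n$, it is a probability measure. Also $\ex\|\xi p_l\|_2^2=\ex\|p_l\eta\|_2^2=1/n$, so for every $L>0$,
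\begin{equation}\label{eqhalfmoment}
\int\min(t^{-1/2},L)\,d\rho_n\le\sum_l\ex\|Y_l\|_1\le M\sum_l\ex\bigl(\|\xi p_l\|_2\|p_l\eta\|_2\bigr)\le M .
\end{equation}

For $k\ge2$, the moment $\int t^{k-1}d\rho_n$ is the sum of $n^{-2k}\sum_lW(p_l)$ over the patterns of length $2k$ in which every row index and every column index occurs equally often at odd and at even positions. Only $O(n^{2k-1})$ of these are not paired, and each has $\sum_l|W(p_l)|\le M^{2k-2}$ by \eqref{eqholder}. There are $O(n^{2k})$ paired patterns, and those that are not cycles have $\sum_l|W(p_l)|=O(n^{-1/2})$ by Lemma~\ref{lemnoncycle}. Finally, there are $(1-o(1))n^{2k}$ cycles of each kind. By Lemmas~\ref{lemsplit} and~\ref{lemrep},
\[\lim_{n\to\infty}\int t^{k-1}d\rho_n=\langle C_+^{k-1}\omega,\omega\rangle+\langle C_-^{k-1}\omega,\omega\rangle=\int t^{k-1}d\sigma .\]

All moments being bounded, a subsequence of $\rho_n$ converges weakly, and in every moment, to a probability measure $\rho$. The measures $t\,d\rho$ and $t\,d\sigma$ have the same moments and the second has compact support, so they are equal. By \eqref{eqhalfmoment}, $\int t^{-1/2}d\rho\le M$. In particular $\rho$ has no atom at $0$, and hence $\rho=\sigma$.
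\end{proof}

It remains to see that projecting the rows by $Q_\pm$ keeps them boolean.

\begin{lemma}\label{lemboolean}
For every $a\in G$, the functions $Q_+\omega_{a,1}$ and $Q_-\omega_{a,1}$ are the indicators of two sets that partition $\Gamma_{a,1}$.
\end{lemma}

\begin{proof}
Let $j,l\ge1$. By \eqref{eqPhi}, the inner product of $P_{c_j}\cdots P_{c_1}\omega_{a,1}$ with $P^-_{c_l'}\cdots P^-_{c_1'}\omega_{a,1}$ is
\[\nu_b\,\tau\Bigl(\Phi(a,c_1)\cdots\Phi(c_{j-1},c_j)\,\alpha(c_jb)\,\Phi^-(a,c_1')\cdots\Phi^-(c_{l-1}',c_l')\,\alpha(c_l'b)^{-1}\Bigr).\]
Write each $\Phi$ and $\Phi^-$ as a mean over a new column variable, and average over the $c_i$ and $c_i'$. This expresses $\langle C_+^j\omega_{a,1},C_-^l\omega_{a,1}\rangle$ as the density of a connected paired pattern in which the row variable $a$ is held fixed. The factor $\alpha(c_jb)$ is followed by one of the form $\alpha(ab')^{-1}$, so the pattern is not a cycle. By Lemmas~\ref{lemsplit} and~\ref{lemnoncycle}, the inner product is zero.

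The functions $C_+^j\omega_{a,1}$ and $C_-^l\omega_{a,1}$ are nonnegative, so their supports are disjoint. Since $f_\pm=Q_\pm\omega_{a,1}$ lies in the closed span of $\{C_\pm^j\omega_{a,1}:j\ge1\}$, the functions $f_+$ and $f_-$ also have disjoint supports. By Lemmas~\ref{lemrep} and~\ref{lemtrace}, $\|f_+\|^2+\|f_-\|^2=1$, and therefore
\[\|\omega_{a,1}-f_+-f_-\|^2=1-\|f_+\|^2-\|f_-\|^2=0 .\qedhere\]
\end{proof}

Replacing $\alpha$ by $\alpha^-$ if necessary, we assume from now on that $\sigma_+$ has mass at least $1/2$, and we write $Q=Q_+$. By Lemma~\ref{lemboolean} and the action of $H$, for every $\gamma\in G\times H$ there is a set $R_\gamma\subseteq\Gamma_\gamma$ with
\[Q\omega_\gamma=\one_{R_\gamma}\qquad\hbox{and}\qquad m(R_\gamma)\ge1/2 .\]
By Lemma~\ref{lemtrace}, there is $u\in\HH$ with $C^{1/4}u=Q\omega$ and $\|u\|^2\le M$. For a row $\gamma$, and a set $E\subseteq\Omega$ of finite positive measure, put
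\[u_\gamma=\pi(\gamma)^{-1}u\qquad\hbox{and}\qquad v_E=\frac{C^{1/4}\one_E}{m(E)} .\]
These vectors of $\HH$ form the factorization that we were after, since
\begin{equation}\label{eqfactor}
\langle u_\gamma,v_E\rangle=\frac{m(R_\gamma\cap E)}{m(E)} .
\end{equation}

\section{The potential function}\label{secpotential}

Following~\cite{gh}, we weight the squared length of each vector by the mass of $1$-entries it represents. The \emph{potential} of a finite partition $\mathcal P$ of $R_{1,1}$ into sets of positive measure is
\begin{equation}
\Pi(\mathcal P)=\sum_{E\in\mathcal P}m(E)\|v_E\|^2 .
\end{equation}
In~\cite{gh} the potential is driven down by projecting the vectors. Here it is driven up by splitting them, each $v_E$ being an average of column vectors as in~\cite{bghjn}.

\begin{lemma}\label{lempotential}
Every such partition has $\Pi(\mathcal P)\le M$.
\end{lemma}

\begin{proof}
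Put $e_E=\one_E/\sqrt{m(E)}$. The translates of $\Gamma_{1,1}$ by $H$ are disjoint, so the vectors $h\cdot e_E$, for $h\in H$ and $E\in\mathcal P$, are orthonormal. For $\delta>0$ let $B=C^{-1/4}\one_{(\delta,1]}(C)$. By the definition of $C$ and Bessel's inequality,
\[\sum_E\langle CBe_E,Be_E\rangle=\mu_a\sum_{E,h}|\langle Be_E,\omega_{a,h}\rangle|^2
=\mu_a\sum_{E,h}|\langle h\cdot e_E,B\omega_{a,1}\rangle|^2\le\mu_a\|B\omega_{a,1}\|^2 .\]
The right side equals $\|B\omega\|^2$ by Lemma~\ref{lemrep}, and this is at most $M$ by Lemma~\ref{lemtrace}. As $\delta\to0$, the left side tends to $\sum_E\|C^{1/4}e_E\|^2=\Pi(\mathcal P)$.
\end{proof}

\begin{lemma}[Finding a block]\label{lemblock}
There is a set $U\subseteq R_{1,1}$ of positive measure such that each $R_\gamma$ either contains $U$ or is disjoint from it.
\end{lemma}

\begin{proof}
Choose $\mathcal P$ whose potential is within $1/(16M)$ of the supremum. If $\mathcal P'$ refines $\mathcal P$, then each $v_E$ is the weighted average of the $v_F$ over the parts $F\subseteq E$ of $\mathcal P'$. Hence
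\begin{equation}\label{eqincrement}
\sum_{E\in\mathcal P}\ \sum_{F\in\mathcal P',\,F\subseteq E}m(F)\|v_F-v_E\|^2=\Pi(\mathcal P')-\Pi(\mathcal P)\le\frac1{16M}.
\end{equation}
For each $E\in\mathcal P$ and each row $\gamma$, call the smaller of $E\cap R_\gamma$ and $E\setminus R_\gamma$ a \emph{minority set}, choosing one of them in case of a tie. If $F$ lies in this set, then \eqref{eqfactor} gives $|\langle u_\gamma,v_F-v_E\rangle|\ge1/2$, and so $\|v_F-v_E\|^2\ge1/(4M)$.

Refining $\mathcal P$ by finitely many rows and applying \eqref{eqincrement}, we see that every finite union of minority sets has measure at most $1/4$. The same is then true of the essential union of all of them. Since $m(R_{1,1})\ge1/2$, deleting this union from some $E\in\mathcal P$ leaves a set $U$ of positive measure, and $U$ lies on the majority side of $E$ for every row.
\end{proof}

The rows that contain $U$ form a large and highly structured set. Recall that $B(K)$ denotes the space of matrix coefficients of unitary representations of a group $K$; it is the dual of the group $C^*$-algebra. Call a subset of $G\times H$ a \emph{large matching} if no two of its points share a coordinate, and its projection to $G$ cannot be covered by finitely many cosets of subgroups of infinite index.

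\begin{corollary}\label{cormatching}
The set $\Lambda=\{\gamma:U\subseteq R_\gamma\}$ is a large matching, and $\one_\Lambda\in B(G\times H)$.
\end{corollary}

\begin{proof}
By \eqref{eqfactor} and Lemma~\ref{lemblock}, $\one_\Lambda(\gamma)=\langle\pi(\gamma)v_U,u\rangle$. Distinct rows that share a coordinate are disjoint, so they cannot both contain $U$. If $\Lambda_G$ is the projection of $\Lambda$ to $G$, then
\[\langle CQ\one_U,Q\one_U\rangle=\mu_a\sum_h|\langle\one_U,Q\omega_{a,h}\rangle|^2=m(U)^2\mu(\one_{\Lambda_G}).\]
The left side is positive, because $\langle Q\one_U,\omega\rangle=m(U)>0$ and $C$ is injective on the range of $Q$. As $\mu$ vanishes on cosets of infinite index, $\Lambda$ is large.
\end{proof}

\section{Proof of the main theorem}\label{secproof}

To turn a large matching into an embedding we use Host's idempotent theorem, stated here with the usual normal form for boolean combinations of cosets.

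\begin{theorem}[\cite{host}]\label{thmhost}
Let $K$ be a discrete group and suppose that $\one_\Lambda\in B(K)$. Then $\Lambda$ is a finite union of sets $L\setminus(L_1\cup\cdots\cup L_r)$, where $L$ is a left coset of a subgroup $K_0$, and the $L_i\subseteq L$ are left cosets of subgroups of infinite index in $K_0$.
\end{theorem}

The deduction below is the one used for piecewise affine maps in~\cite[Lemma~1.2]{is}.

\begin{lemma}\label{lemembed}
If $\Lambda\subseteq G\times H$ is a large matching and $\one_\Lambda\in B(G\times H)$, then $G$ virtually embeds in $H$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thmhost}. Since $\Lambda$ is large, for one of the pieces the subgroup $K_0$ projects onto a finite-index subgroup $G_1$ of $G$. Suppose that $\gamma\in K_0$ has a trivial coordinate. By Neumann's lemma, some $x\in L$ lies outside all the cosets $L_i$ and $L_i\gamma^{-1}$. Then $x$ and $x\gamma$ belong to $\Lambda$ and share a coordinate, so $\gamma=1$. Thus $K_0$ is the graph of an injective homomorphism $G_1\to H$.
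\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmmain}]
If a subgroup $G_1$ of index $n$ in $G$ embeds in $H$, then $A(G)\cong A(G_1)^n$ is a direct summand of $A(H)^n$ by \eqref{eqsubgroup}.

For the converse, note that $A(H)^n\cong A(H\times\ZZ/n\ZZ)$, and that a group which virtually embeds in $H\times\ZZ/n\ZZ$ virtually embeds in $H$. So we may assume that $n=1$. Let $\iota:A(G)\to A(H)$ and $\Psi:A(H)\to A(G)$ be the inclusion of the summand and the projection onto it. They are homomorphisms between semisimple commutative Banach algebras, so both are bounded, say by $M\ge1$. Since $\Psi$ is onto, composing it with the characters of $A(G)$ shows that $\Psi f=f\circ\alpha$ for an injection $\alpha:G\to H$. For $h\notin\alpha(G)$, the function $\one_{\{h\}}$ lies in $\ker\Psi$ and so annihilates the range of $\iota$. Thus $\iota=T$ and $\Psi=T^*$ on finitely supported functions. Both are bounded by $M$ for $\|\cdot\|_1$, hence by duality for $\|\cdot\|_\infty$, and $\alpha$ is $M$-admissible.

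If $G$ is not virtually abelian, then, as it is not exceptional, none of its finite-index subgroups has finite commutator subgroup. Corollary~\ref{cormatching} and Lemma~\ref{lemembed} then give the result.

The virtually abelian case is essentially Host's, and we include the short argument. Restricting $\alpha$, we may assume that $G$ is abelian. For a character $\chi$ of $G$, let $f_\chi$ be $\chi\circ\alpha^{-1}$ on $\alpha(G)$ and $0$ elsewhere on $H$. For finitely supported $y$,
\[\Bigl|\sum_hy(h)f_\chi(h)\Bigr|\le\|T^*y\|_\infty\le M\|y\|_\infty,\]
so $f_\chi$ has norm at most $M$ in $B(H)$. The indicator of the graph of $\alpha$ is
\[(g,h)\longmapsto\int_{\widehat G}\overline{\chi(g)}f_\chi(h)\,d\chi .\]
It lies in $B(G\times H)$, because the balls of that space are convex and closed under pointwise limits. The graph is a large matching by Neumann's lemma, and Lemma~\ref{lemembed} finishes the proof.
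\end{proof}

\end{document}
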